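\documentclass[12pt,leqno]{amsart}
\usepackage{a4wide}
\usepackage{amsthm,amssymb,amsfonts,mathrsfs,enumerate,stmaryrd}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\newcommand{\R}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bM}{\mathbf M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
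\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\genus}{{\textsl{g}}}

\begin{document}

\title{Generic regularity of area-minimizing surfaces with smooth boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for an open and dense set of smooth closed curves in a Euclidean space of any dimension, the area-minimizing integral current spanning the curve is unique and is a smooth embedded compact surface with boundary. This is the oriented counterpart of a theorem of White for flat chains modulo two. The main step is a boundary regularity theorem which holds in every smooth Riemannian manifold: for a residual set of curves, no area-minimizing current has a boundary branch point or a sequence of singularities converging to the boundary.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Gamma$ be a smooth closed oriented curve in $\R^{2+n}$. Plateau's problem for $\Gamma$ has two standard formulations. In that of Douglas and Rad\'o one prescribes the genus $\genus$ and minimizes among maps; we write $A_\genus(\Gamma)$ for the infimum of their areas. In that of Federer and Fleming \cite{FF} one minimizes mass among the integral currents with boundary $\cur\Gamma$, and the topology is left free. A minimizer then always exists, and the basic question is whether it is a surface in the ordinary sense.

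For $n=1$ it is smooth and embedded up to the boundary, by the theorem of Hardt and Simon \cite{HS}. For $n\geq2$ it can have interior branch points and self-intersections, which are isolated by the work of Chang \cite{Chang}, completed in \cite{DSS}. The behavior at the boundary can be much worse. Allard's theorem \cite{AllB} gives regularity at the points of density $\frac12$, and the regular points are dense in $\Gamma$ by \cite{DDHM} (see \cite{NR,FR} for boundaries with multiplicity). However, \cite{DDHM} contains a smooth curve in $\R^4$ whose minimizer has infinitely many singularities, and \cite{DDH} contains a minimizer of infinite genus with smooth boundary, for a smooth metric on $\R^4$ close to the Euclidean one. White \cite{White97} asked whether real analyticity of $\Gamma$ forces finite topology. De Lellis and Zhao \cite{DZ} proved a linearized version of this statement, for multivalued minimizers of the Dirichlet energy.

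In this paper we ask whether any of these singularities survives a perturbation of the curve. For unoriented surfaces, that is, for flat chains modulo two, White \cite{White85} proved that almost every curve bounds only smooth embedded minimizers. In that setting there are neither branch points nor tangent planes of higher multiplicity. For integral currents, generic regularity is known for two-dimensional \emph{cycles} when the ambient \emph{metric} is perturbed \cite{Moore,White19}, and it is false for higher dimensional ones \cite{Liu1,Liu2}. For perturbations of the boundary there are generic uniqueness theorems \cite{Morgan78,CMMS}, and there is the theory of B\"ohme and Tromba \cite{BT} for minimal disks. Methods of the latter kind require the topology to be finite, which is exactly what may fail for currents. We prove the following.

We fix a closed oriented $1$-manifold $\mathsf S$, not necessarily connected. A \emph{curve} in a manifold $M$ is a smooth embedding $\Gamma:\mathsf S\to M$, which we often identify with its image, and $\mathscr C(M)$ is the space of curves with the $C^\infty$ topology.

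\begin{theorem}[Generic regularity]\label{t:main}
For every $n\geq1$ there is an open and dense set $\mathcal O\subset\mathscr C(\R^{2+n})$ such that each $\Gamma\in\mathcal O$ bounds exactly one area-minimizing integral current, and this current is a smooth embedded compact surface with boundary $\Gamma$, taken with multiplicity one.

The same holds for every complete smooth metric on $\R^{2+n}$ which admits a proper nonnegative smooth function with positive definite Hessian.
\end{theorem}

In particular, if $\Gamma\in\mathcal O$ is connected, then $A_\genus(\Gamma)$ is eventually constant and the Federer--Fleming minimizer is an embedded Douglas minimizer. The second part covers Cartan--Hadamard metrics and small compactly supported perturbations of the Euclidean metric.

Most of the paper is devoted to the next theorem. It is local in the current and needs no assumption on the ambient manifold.

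\begin{theorem}[Generic boundary regularity]\label{t:bdry}
Let $(M,g)$ be a smooth Riemannian manifold of dimension $2+n\geq3$. There is a residual set $\mathcal R\subset\mathscr C(M)$ with the following property. Let $\Gamma\in\mathcal R$ and let $T$ be an integral current which is area-minimizing in an open set $U$ and has boundary $\cur\Gamma$ there. Then every $p\in\Gamma\cap U$ has a neighborhood in which
\[
T=\cur\Sigma+T',
\]
where $\Sigma$ is a smooth embedded minimal surface with boundary $\Gamma$ and $T'$ is a finite (possibly empty) sum of branched minimal disks which meet $\Sigma$ only at $p$.
\end{theorem}

Thus, for $\Gamma\in\mathcal R$, the interior and boundary singular points form together a discrete set, and every compactly supported minimizer has finite topology. By the examples of \cite{DDHM,DDH}, neither conclusion holds for all smooth curves. The two theorems neither use nor imply an answer to White's question, since analytic curves form a meager set.

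\subsection{The role of the linearized model}
The difficult boundary points are those where the tangent cone is a plane, counted $Q\geq2$ times on one side of $\Gamma$ and $Q-1$ times on the other. If the sheets of $T$ separate at a finite order at such a point, we show that a piece without boundary splits off. This uses the classification of homogeneous minimizers in \cite{DZ}. Otherwise all the sheets agree to infinite order with a formal minimal surface through $\Gamma$, as in the examples above.

We show that the second alternative is a strong restriction on the curve. To do so we superpose on $\Gamma$ a helix of frequency $k$ and amplitude $k^{-\kappa}$, where $\kappa$ is large and fixed. If a point of infinite order were present for arbitrarily large $k$, a blow-up at scale $1/k$ would produce an entire minimizer of the linearized problem whose sheets agree to infinite order at the origin. Although the metric and the original curve are only smooth, the data of this limit problem are real analytic. By \cite{DZ} all its sheets then coincide with one harmonic function. That function has polynomial growth on \emph{both} sides of the real axis and oscillates along it, which is impossible. The argument needs neither a center manifold nor a unique continuation theorem at the singular points of the current.

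Several tools are adapted from earlier work. The comparison with harmonic extensions of slices comes from White's epiperimetric inequality \cite{White83}, and its use to obtain a rate of convergence from \cite{Chang,DS,DZ}. We organize it around a monotone quantity in the manner of Weiss \cite{Weiss}. The scaling argument of Corollary \ref{c:scaling} is Simon's \cite{Simon}. Once the topology is finite we argue by transversality, in the spirit of \cite{BT,Moore,White19}, with weighted spaces as in \cite{Joyce}.

\subsection{Plan of the paper}
Section \ref{s:prelim} recalls the results we need and reduces Theorem \ref{t:bdry} to a nowhere density statement. In Section \ref{s:comparison} we compare the excess of a current with the Dirichlet energy, and in Section \ref{s:compact} we deduce a compactness theorem. Section \ref{s:tangent} proves the uniqueness of tangent functions and the splitting at points of finite order. Section \ref{s:expansion} gives uniform estimates at the remaining points. The last two sections contain the proofs of Theorems \ref{t:bdry} and \ref{t:main}.

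\section{Reduction and preliminaries}\label{s:prelim}

\subsection{Two-dimensional minimizers}
We use the following known facts.

\begin{theorem}\label{t:known}
Let $T$ be a two-dimensional integral current which is area-minimizing in an open subset of a smooth Riemannian manifold, and whose boundary there is a smooth curve $\cur\Gamma$.
\begin{enumerate}[(a)]
\item \cite{Chang,DSS} Near each point of $\spt T\setminus\Gamma$, $T$ is a finite sum of branched minimal disks with positive integer multiplicities. Each disk is embedded away from its center, and distinct disks meet only at the center.
\item \cite{HM,DNS} At each $p\in\Gamma$ the tangent cone is unique and equals
\begin{equation}\label{e:cone}
Q\cur{\pi^+}+(Q-1)\cur{\pi^-}+\textstyle\sum_i\theta_i\cur{\pi_i}.
\end{equation}
Here $Q$ and the $\theta_i$ are positive integers, $\pi^\pm$ are the halves into which $T_p\Gamma$ divides an oriented plane $\pi$, and the planes $\pi,\pi_1,\pi_2,\ldots$ meet pairwise only at the origin. The rescalings of $T$ at scale $r$ converge to the cone at the rate of a positive power of $r$, in the flat distance, in mass ratio, and in the Hausdorff distance of the supports.
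\item \cite{AllB}, cf.\ \cite{DDHM}. Near a point of density $\frac12$, $T$ is a smooth embedded surface with boundary $\Gamma$.
\end{enumerate}
\end{theorem}

\subsection{Reduction of Theorem \ref{t:bdry}}

\begin{defn}
Let $T$ be as above and $p\in\Gamma$. We say that $T$ is \emph{decomposable} at $p$ if in some neighborhood of $p$ we can write $T=T_0+T_1$, with $\partial T_1=0$ and $\spt T_0\cap\spt T_1=\{p\}$.

For $j\in\NN$ we say that $T$ is \emph{$j$-flat} at $p$ if the following holds. The current is minimizing, with boundary $\cur\Gamma$, in a normal coordinate ball $\bB_{1/j}$ centered at $p$. Its tangent cone is $Q\cur{\pi^+}+(Q-1)\cur{\pi^-}$ with $2\leq Q\leq j$. Finally, in the normal coordinates $(x,y)\in\pi\times\pi^\perp$,
\begin{equation}\label{e:jflat}
|y|\leq j|x|^{1+1/j}\ \text{ on }\spt T,\qquad \int_{\bB_r}|\vec T-\vec\pi|^2\,d\|T\|\leq jr^{2+2/j}\ \text{ for }r\leq1/j .
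\end{equation}
\end{defn}

\begin{theorem}\label{t:nowhere}
Let $I\subset\mathsf S$ be a compact interval and $j\in\NN$. Let $\mathcal W(I,j)$ be the set of those $\Gamma\in\mathscr C(M)$ for which some current is $j$-flat and indecomposable at some point of $\Gamma(I)$. Then $\mathcal W(I,j)$ is nowhere dense.
\end{theorem}

This will be proved in Section \ref{s:corrugation}. To deduce Theorem \ref{t:bdry}, cover $\mathsf S$ by finitely many intervals $I$ and let $\mathcal R$ be the complement of the union of the sets $\mathcal W(I,j)$. Take $\Gamma\in\mathcal R$, $T$ and $p$ as in that theorem. In a decomposition at $p$ both summands are minimizing, and $T_1$ has density at least $1$ at $p$. After finitely many decompositions we thus obtain $T=T_0+T'$ near $p$, where $T_0$ is indecomposable at $p$ and $T'$ is a minimizing cycle whose support meets $\spt T_0$ at most in $p$.

The tangent cone to $T_0$ contains no plane $\pi_i$. Otherwise, by the convergence of the supports, the part of $T_0$ in a thin conical neighborhood of $\pi_i$ would have boundary supported in $\{p\}$, hence no boundary, and would split off. Suppose that $Q\geq2$. The integral in \eqref{e:jflat} equals $2\|T_0\|(\bB_r)-2(T_0\res\bB_r)(dx_1\wedge dx_2)$, so Theorem \ref{t:known}(b) shows that $T_0$ is $j$-flat for large $j$. This contradicts $\Gamma\in\mathcal R$. Hence $Q=1$, and parts (a) and (c) of Theorem \ref{t:known} give the conclusion.

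\subsection{The linear theory}
We identify $\R$ with the first axis of $\R^2$ and write $\bar x$ for the reflection of $x$ across it. Disks in $\R^2$ are denoted by $B_r(x)$, or $B_r$ if $x=0$, and the upper and lower halves of $B_r$ by $B_r^\pm$. We refer to \cite{DS} for $Q$-valued functions. A \emph{$(Q-\frac12)$-map} on $B_r$ is a pair $f=(f^+,f^-)$ of $W^{1,2}$ maps, with $Q$ values in $\R^n$ on $B_r^+$ and $Q-1$ values on $B_r^-$, such that $f^+=f^-+\cur0$ on $\R$. In the language of \cite{DDHM,DZ}, the interface is always $(\R,0)$. We write $f_i(x)$ for the values of $f$, and $f\ominus h$ for the result of subtracting a function $h$ from each of them. We write $f=0$ if all the values vanish. If $\zeta$ is a multivalued map on a circle, $\cD(\zeta)$ is the least Dirichlet energy of a map of the same type on the disk with trace $\zeta$.

\begin{theorem}[De Lellis--Zhao]\label{t:linear}
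Let $f$ be a Dir-minimizing $(Q-\frac12)$-map on $B_R$.
\begin{enumerate}[(a)]
\item \cite[Section 3]{DZ} The maps $f^\pm$ are continuous up to $\R$.
\item \cite[Section 2.1]{DZ} If $h$ is harmonic and vanishes on $\R$, then $f\ominus h$ is Dir-minimizing. One can choose $h$ so that the sum of the values of $f\ominus h$ is the same at $x$ and $\bar x$.
\item \cite[Section 4]{DZ} The function $H(r)=\int_0^{2\pi}|f(r,\theta)|^2d\theta$ satisfies $rH'(r)=2\Dir(f,B_r)$. Where $H>0$ the frequency $\Dir(f,B_r)/H(r)$ is nondecreasing. If it is identically equal to $\lambda$, then $f$ is $\lambda$-homogeneous.
\item \cite[Proposition 6.1]{DZ} If $f\neq0$ is $\lambda$-homogeneous and $\lambda>1$, then $\lambda$ is rational. Moreover there is a $\lambda$-homogeneous harmonic polynomial $P^*$ vanishing on $\R$ (so $P^*=0$ if $\lambda\notin\NN$) such that $f\ominus P^*$ is \emph{separated}: for some $c>0$, each of its values at $x$ is either zero or of norm at least $c|x|^\lambda$.
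\end{enumerate}
\end{theorem}

We also need a direct consequence of the planar interpolation lemma of \cite[Section 3.4]{DZ}: if the $(Q-\frac12)$-maps $\zeta_k$ on a circle are bounded in $W^{1,2}$ and converge uniformly to $\zeta$, then
\begin{equation}\label{e:usc}
\limsup_k\cD(\zeta_k)\leq\cD(\zeta).
\end{equation}

\begin{corollary}\label{c:uc}
Let $f$ be a locally Dir-minimizing $(Q-\frac12)$-map on $\R^2$. Assume that for every $K$ there is a polynomial $P_K$ with $|f\ominus P_K|=O(|x|^K)$ at the origin. Then all the values of $f$ coincide with one harmonic function on $\R^2$ which vanishes on $\R$.
\end{corollary}

\begin{proof}
It suffices to argue on a disk $B_R$. We subtract from $f$ the function $h$ of Theorem \ref{t:linear}(b), and from $P_K$ a Taylor polynomial of $h$. Then $QP_K(x)-(Q-1)P_K(\bar x)=O(|x|^K)$ in the upper half plane, and hence in the whole plane. Exchanging $x$ and $\bar x$ we get $P_K=O(|x|^K)$. So $H$ vanishes to infinite order at $0$. If $H(r_1)>0$ for some $r_1$, Theorem \ref{t:linear}(c) would bound $H$ from below on $(0,r_1)$ by a power of $r$. Thus $H\equiv0$.
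\end{proof}

\section{Comparison with the Dirichlet energy}\label{s:comparison}

\subsection{Adapted coordinates}
We work in coordinates $(x,y)\in\R^2\times\R^n$ in which the boundary is the $x_1$-axis. The symbols $\bM$, $\|T\|$ and $\vec T$ refer to the Euclidean metric of the coordinates. We set $e=e_1\wedge e_2$, $\bC_r=B_r\times\R^n$, $U_\rho=\{|x|<\rho,|y|<\rho\}$ and
\[
\bD(Z)=\int|\vec Z-e|^2d\|Z\|=2\bM(Z)-2Z(dx_1\wedge dx_2),\qquad \bD(T,E)=\bD\bigl(T\res(E\times\R^n)\bigr).
\]
The distance of $T$ from the plane $\{y=0\}$ at scale $r$ is measured by
\[
D(r)=\bD(T,B_r),\qquad N(r)=D(r)^{1/2}+\sup\{|y|:(x,y)\in\spt T\cap\bC_r\}.
\]

\begin{assumption}\label{a:main}
$Q\geq2$, $\alpha\in(0,1]$ and $\Lambda\geq1$ are given, and $\rho\leq1$ is smaller than a constant depending only on $n,Q,\alpha,\Lambda$. The smooth metric $g$ on $U_\rho$ is Euclidean at the origin and $\|g\|_{C^2}\leq\Lambda$. The current $T$ is $g$-area-minimizing in $U_\rho$, its boundary there is the $x_1$-axis, its projection on $\R^2$ is $Q\cur{B_\rho^+}+(Q-1)\cur{B_\rho^-}$, and
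\begin{equation}\label{e:initial}
N(r)\leq\Lambda r^{1+\alpha}\qquad\text{for }r\leq\rho .
\end{equation}
\end{assumption}

From now on all constants may depend on $n,Q,\alpha,\Lambda$, but not on $\rho$. Let $\cE[u]$ be the Euler--Lagrange expression for the $g$-area of the graph of $u:B_\rho\to\R^n$, so that the first variation in the direction $\phi$ is $\int\cE[u]\cdot\phi\,dx$. It is a smooth function of $g$, $Dg$, $Du$ and $D^2u$, affine in $D^2u$, with principal part $-\Delta u$ where $g$ is Euclidean and $Du=0$. The failure of $\{y=0\}$ to be minimal is measured by
\[
m(r)=r^2\sup_{B_r}|\cE[0]| .
\]

Suppose that $u$ is smooth, vanishes on $\R$, and satisfies $Du(0)=0$ and $\|u\|_{C^3(B_\rho)}\leq K$. To \emph{shear by $u$} means to pass to the coordinates $(x,y-u(x))$. The new expression $\cE[0]$ is the old $\cE[u]$, and the new function $N$ is bounded by
\begin{equation}\label{e:shear}
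C\bigl(N(r)+r\sup\nolimits_{B_r}|Du|\bigr).
\end{equation}
Hence Assumption \ref{a:main} holds in the new coordinates, once $\Lambda$ and $\rho$ are changed by factors which depend only on $K$ and on the old constants.

\subsection{Slices}
Call a disk $B=B_s(x_0)$ \emph{admissible} if it is centered on $\R$ or disjoint from $\R$. Let $\theta$ be the polar angle around $x_0$. For almost every $s$ the slice $\gamma_s=\langle T,|x-x_0|,s\rangle$ is an integral current. Its excess length $\ell(s)=\bM(\gamma_s)-\gamma_s(s\,d\theta)\geq0$ satisfies, by the coarea formula,
\begin{equation}\label{e:coarea}
2\int_{s_1}^{s_2}\ell(s)\,ds\leq\bD\bigl(T,B_{s_2}(x_0)\setminus B_{s_1}(x_0)\bigr).
\end{equation}

\begin{prop}[Comparison]\label{p:comp}
There is $\eps_0>0$ with the following property. Under Assumption \ref{a:main}, let $B=B_s(x_0)\subset B_r$ be admissible, where $r\leq\rho$ and $s$ is outside a null set, and suppose that $\eps:=(\ell(s)/s)^{1/4}\leq\eps_0$. Then there is a Lipschitz map $\zeta$ on $\partial B$, with $Q-\frac12$, $Q$ or $Q-1$ values according to the position of $B$, such that $|\zeta_i|\leq N(r)$ and
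\begin{align}
&\int_{\partial B}|\zeta'|^2\leq2(1+C\eps)\ell(s),\label{e:comp1}\\
&\Bigl|\gamma_s(\psi\,d\theta)-\int_0^{2\pi}\sum_i\psi(\theta,\zeta_i)\,d\theta\Bigr|\leq C\eps\,\ell(s)\sup_{|y|\leq N(r)}|\partial_y\psi|\quad\text{for all smooth }\psi(\theta,y),\label{e:comp2}\\
&\bD(T,B)\leq(1+Cr)\cD(\zeta)+C\eps s\,\ell(s)+C\frac{s^2}{r^2}\bigl(rN(r)^2+N(r)m(r)\bigr).\label{e:comp3}
\end{align}
Moreover, with $\sigma=1/(2Q)!$, there are numbers $A_\mu\geq0$, $\mu\in\{0,\sigma,2\sigma,\ldots\}$, such that
\begin{equation}\label{e:fourier}
\int_0^{2\pi}|\zeta|^2d\theta=\sum A_\mu,\qquad s\int_{\partial B}|\zeta'|^2=\sum\mu^2A_\mu,\qquad\cD(\zeta)\leq\sum\mu A_\mu .
\end{equation}
\end{prop}

\begin{proof}
\textit{Step 1. Almost minimality of the excess.} Let $F(x,y,\xi)$ be the $g$-norm of a $2$-vector $\xi$. The differential $\partial_\xi F(x,0,e)$ is a $2$-form
\[
F(x,0,e)\,dx_1\wedge dx_2+\sum_i\beta_i\wedge dy_i+\sum_{i<l}O(|x|)\,dy_i\wedge dy_l,
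\]
where the $\beta_i$ are $1$-forms on $B_\rho$. Consider the closed form $\omega=F(x,0,e)\,dx_1\wedge dx_2-d(\sum y_i\beta_i)$. If $\xi$ is a simple unit $2$-vector, then $|dy_i\wedge dy_l(\xi)|\leq C|\xi-e|^2$. Expanding $F$ first in $y$ and then in $\xi$ we therefore find
\[
F(x,y,\xi)-\omega(\xi)=\tfrac12|\xi-e|^2+y\cdot E(x)+O\bigl(|x||\xi-e|^2+|y||\xi-e|+|y|^2\bigr),
\]
where $E_i=\partial_{y_i}F(x,0,e)+d\beta_i(e)$. Integrating over the graph of $t\phi$, with $\phi$ compactly supported, and letting $t\to0$, we see that $E=\cE[0]$. In $\bC_r$ the error term is at most $Cr|\xi-e|^2+C|y|^2/r$.

Let $Z$ be an integral current supported in $\overline B\times\{|y|\leq N(r)\}$, with the same boundary as $T\res(B\times\R^n)$. The two currents give the same value to $\omega$, and the mass of each is at most $Q\pi s^2$ plus half its excess $\bD$. Since $N(r)\leq r$ and $m(r)\leq Cr^2$, the minimality of $T$ yields
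\begin{equation}\label{e:almost}
\bD(T,B)\leq(1+Cr)\bD(Z)+C\frac{s^2}{r^2}\bigl(rN(r)^2+N(r)m(r)\bigr).
\end{equation}

\textit{Step 2. Straightening the slice.} We treat a disk centered on $\R$, the other case being simpler. The rest of the construction is scale invariant, so we take $s=1$ and write $\ell=\eps^4$. We may assume $\ell>0$, since otherwise the slice is already a graph. By \cite[4.2.25]{Fed}, the slice is the sum, without cancellation, of countably many loops and of one arc which joins the two points of $\partial B\cap\R$. If one of these curves sweeps the angle $\Theta_i$, its length is $\Theta_i+\ell_i\geq|\Theta_i|$, where $\sum\ell_i=\ell$. The angle is an odd multiple of $\pi$ for the arc and an even one for the loops. A curve with $\Theta_i\leq0$ is therefore a loop with $\Theta_i=0$ and length $\ell_i$. We fill it in the flat cylinder $\partial B\times\R^n$ by a cone of area at most $\ell_i^2$.

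The remaining curves have total length at most $2\pi Q+1$. We cut them into pieces with lengths in $[\eps^3,2\eps^3]$ and replace each piece by the geodesic chord in the cylinder. Consider a piece of length $L$ which sweeps the angle $L-\ell'$, so that $\ell'\leq\eps L$. Its vertical displacement $v$ satisfies $|v|^2\leq2L\ell'$. The chord is thus a graph, with Dirichlet energy $|v|^2/(L-\ell')\leq2\ell'/(1-\eps)$. The unit tangent $\mathbf t$ of the piece satisfies $\int|\mathbf t-\partial_\theta|^2=2\ell'$. So the piece stays within $C(L\ell')^{1/2}$ of the chord, and the linear homotopy between them has area at most $CL(L\ell')^{1/2}$. By the Cauchy--Schwarz inequality these areas add up to at most $C\eps^3\ell^{1/2}=C\eps\ell$.

The chords form the graph $\mathbf G_\zeta$ of a Lipschitz $(Q-\frac12)$-map which satisfies \eqref{e:comp1}, and we have built a current $Z_0$ in $\partial B\times\{|y|\leq N(r)\}$ with $\partial Z_0=\gamma_s-\mathbf G_\zeta$ and $\bM(Z_0)\leq C\eps\ell$. Stokes' theorem gives \eqref{e:comp2}.

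The map $\zeta$ unwinds to functions on circles of length $2\pi q$ and to one function on an interval of length $(2q-1)\pi$ which vanishes at the endpoints, always with $q\leq Q$. Expand the former in Fourier series and the latter in a sine series. All the frequencies $\mu$ are multiples of $\sigma$. Extending each mode of frequency $\mu$ to a $\mu$-homogeneous function we get \eqref{e:fourier}, as in \cite[Section 5.2]{DZ}.

\textit{Step 3. The competitor.} Given $\delta>0$, take an extension $G$ of $\zeta$ with $\Dir(G)<\cD(\zeta)+\delta$. After shrinking it and inserting a thin annulus, we may assume that $G$ is Lipschitz near $\partial B$. Add the sheet $\cur0$ on $B^-$, which gives a $Q$-valued map. By the Lusin-type approximation of \cite[Section 2]{DS}, there are Lipschitz maps $G^t$ which agree with this map near $\partial B$ and outside sets $E_t$ with $|E_t|\to0$, and whose energies converge to $\Dir(G)$. Composing the values with the projection onto a ball, we may assume that they have norm at most $N(r)$.

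The graph of $G^t$ is an integral current whose boundary is the graph of its trace \cite{DS2}. Since the domain has dimension two, $\bD(\mathbf G_{G^t})\leq\Dir(G^t)$. The graph contains the zero sheet over $B^-\setminus E_t$, so subtracting $\cur{B^-}$ increases $\bD$ by at most $4|E_t|$. Apply \eqref{e:almost} to $Z=\mathbf G_{G^t}-\cur{B^-}+Z_0$, pass to the limit in $t$, and let $\delta\to0$. This proves \eqref{e:comp3}.
\end{proof}

\section{Compactness}\label{s:compact}

In the next statement the heights $h_k$ may be much smaller than any power of the radii $r_k$.

\begin{theorem}[Blow-up]\label{t:blowup}
Let $(T_k,g_k,\rho_k)$ satisfy Assumption \ref{a:main} with fixed $Q,\alpha,\Lambda$. Let $r_k\leq\rho_k/4$ and $h_k>0$ satisfy
\[
r_k\to0,\qquad h_k/r_k\to0,\qquad N_k(4r_k)=O(h_k),\qquad m_k(4r_k)=o(h_k),
\]
and set $\iota_k(x,y)=(x/r_k,y/h_k)$. Then there are a subsequence and a Dir-minimizing $(Q-\frac12)$-map $f$ on a neighborhood of $\overline B_2$ such that:
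\begin{enumerate}[(i)]
\item $r_k^{-2}\int\psi\circ\iota_k\,d\|T_k\|\to\int\sum_i\psi(x,f_i(x))\,dx$ for every $\psi\in C_c(\bC_2)$;
\item $h_k^{-2}D_k(sr_k)\to\Dir(f,B_s)$ for $s\leq2$;
\item in $\bC_2$, the set of limit points of the sets $\iota_k(\spt T_k)$ contains the graph of $f$ and is contained in the union of this graph with $\{y=0\}$.
\end{enumerate}
In particular, $N_k(r_k)=o(h_k)$ if $f=0$.
\end{theorem}

If the hypotheses hold with $Rr_k$ in place of $r_k$ for every $R$, a diagonal argument gives a limit which is locally Dir-minimizing on $\R^2$.

\subsection{Proof of Theorem \ref{t:blowup}}
We dilate space by $1/r_k$ and rename $h_k/r_k$ as $h_k$. Thus $T_k$ lives in $\bC_4$, $h_k\to0$, and the last term of \eqref{e:comp3} is $o(h_k^2)s^2$.

\textit{Step 1. The limit.} The current $T_k+\cur{B_4^-}$ has no boundary in $\bC_4$, projects to $Q\cur{B_4}$ and has excess $O(h_k^2)$. We apply to it the Lipschitz approximation \cite[Proposition 2.2]{DS3}, which does not require minimality, with threshold $h_k$ for the maximal function of the excess. It gives a set $K_k\subset B_3$ with $|B_3\setminus K_k|\leq Ch_k$, over which the current is the graph of a $Q$-valued map $f_k$ on $B_3$ with Lipschitz constant $Ch_k^{1/2}$. Then $\Dir(f_k)\leq Ch_k^2$, and after truncation $|f_k|\leq Ch_k$. The mass of $T_k$ over $B_3\setminus K_k$ tends to zero.

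Along a subsequence $f_k/h_k$ converges in $L^2$ to a $Q$-valued $W^{1,2}$ map $\tilde f$. At almost every point of $K_k\cap B_3^-$ where $0$ is not a value of $f_k$, the current $T_k$ has a negatively oriented sheet. Such points have measure $O(h_k^2)$. Hence $\tilde f$ is obtained from a $(Q-\frac12)$-map $f$ by adding $\cur0$ on $B_3^-$, and (i) holds in $\bC_3$. For every open $E\subset B_3$ we also have
\begin{equation}\label{e:lsc}
\Dir(f,E)\leq\liminf_kh_k^{-2}\int_{E\cap K_k}|Df_k|^2\leq\liminf_kh_k^{-2}\bD(T_k,E).
\end{equation}
For the first inequality, compose with the energy preserving embedding of \cite[Corollary 2.2]{DS} and note that multiplying the gradients by $\mathbf 1_{K_k}$ does not change their weak limit.

\textit{Step 2. Minimality.} By Fubini's theorem and Fatou's lemma we can pass to a subsequence and choose $s\in(\frac52,3)$ with the following properties: $\ell_k(s)=O(h_k^2)$; the maps $f_k/h_k$ converge in $L^2(\partial B_s)$ to the trace of $\tilde f$; the length of $\partial B_s\setminus K_k$ and the mass of the slice over this set tend to zero. Let $\zeta_k$ be given by Proposition \ref{p:comp}. The maps $\zeta_k/h_k$ are bounded in $W^{1,2}$. Applying \eqref{e:comp2} to functions $\psi(\theta,y/h_k)$, we see that their only possible uniform limit is $f|_{\partial B_s}$. By \eqref{e:comp3} and \eqref{e:usc},
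\[
\limsup_kh_k^{-2}D_k(s)\leq\cD(f|_{\partial B_s})\leq\Dir(f,B_s).
\]
Together with \eqref{e:lsc} this shows that $f$ is Dir-minimizing in $B_s$. Using \eqref{e:lsc} on smaller disks and on the complementary annuli we get (ii).

\textit{Step 3. A Morrey estimate.} Fix $x_0\in B_2$ and set $d(s)=\bD(T_k,B_s(x_0))$. For $s\leq\frac18$, \eqref{e:coarea} gives an admissible disk $B$ with $B_s(x_0)\subset B\subset B_{8s}(x_0)$ whose slice satisfies $s\ell\leq d(8s)-d(s)$. Indeed, we center $B$ at $x_0$ if $B_{2s}(x_0)$ misses $\R$, and otherwise at the nearest point of $\R$. If $d(8s)\leq\eps_0^4s^2$, Proposition \ref{p:comp} applies, and $\cD(\zeta)\leq Cs\ell$ by \eqref{e:comp1} and \eqref{e:fourier}. Thus $d(s)\leq C(d(8s)-d(s))+Ch_k^2s^2$. Filling the hole and iterating, we find $\beta\in(0,1)$ such that
\begin{equation}\label{e:morrey}
d(s)\leq Ch_k^2s^{2\beta},
\end{equation}
as long as the right hand side is a sufficiently small multiple of $s^2$. For any fixed $\eta>0$ and large $k$, this covers all $s\in[\eta h_k,1]$.

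\textit{Step 4. The supports.} The first inclusion in (iii) follows from (i). Suppose that $z_k=(x_k,y_k)\in\spt T_k$ and $(x_k,y_k/h_k)\to(x_0,y_0)\in\bC_2$, where $y_0\neq0$ and $(x_0,y_0)$ is not on the graph of $f$. As $f$ is continuous, there is $\eta>0$ such that the ball of radius $3\eta$ around $y_0$ contains neither $0$ nor any value taken by $f$ near $x_0$. Let $0\leq\psi\leq1$ be smooth, supported in this ball, and equal to $1$ within distance $2\eta$ of $y_0$. Define $\Phi_k\in L^1$ by $\int\Phi_k\phi=T_k(\psi(y/h_k)\phi(x)\,dx_1\wedge dx_2)$.

We estimate the variation of $\Phi_k$ as in the Jerrard--Soner inequality, cf.\ \cite{DS3}. If $\chi$ is a $1$-form compactly supported in $B_s(x_k)$, then $\int\Phi_k\,d\chi=-T_k(d[\psi(y/h_k)]\wedge\chi)$. There is no boundary term because $\psi(0)=0$. The form on the right vanishes on $e$, so the Cauchy--Schwarz inequality and \eqref{e:morrey} give
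\[
|D\Phi_k|(B_s(x_k))\leq C_\eta s^{1+\beta}\qquad\text{for }\eta h_k\leq s\leq1 .
\]
By the Poincar\'e inequality on dyadic disks, the averages of $\Phi_k$ on $B_s(x_k)$ and on $B_{\eta h_k}(x_k)$ differ by at most $C_\eta s^\beta$. For small fixed $s$ the first average tends to zero, by (i). On the other hand the ball of radius $\eta h_k$ around $z_k$ misses the boundary, and $\psi(y/h_k)=1$ on it. By the interior monotonicity formula and \eqref{e:morrey}, the second average is at least $c-o(1)$ for some $c>0$. For small $s$ this is a contradiction. \qed

\subsection{Two a priori estimates}

\begin{corollary}\label{c:scaling}
Under Assumption \ref{a:main}, let $\kappa>1$ be irrational. Suppose that $N(\rho)\leq A$, that $m(r)\leq A(r/\rho)^\kappa$ for $r\leq\rho$, and that $N(r)=O(r^\kappa)$. Then $N(r)\leq C(\kappa)A(r/\rho)^\kappa$ for $r\leq\rho$.
\end{corollary}

\begin{proof}
Otherwise there is a sequence for which the finite numbers $M_k=\sup_rN_k(r)(r/\rho_k)^{-\kappa}$ satisfy $M_k/A_k\to\infty$. Choose $r_k$ with $h_k:=N_k(r_k)\geq\frac12M_k(r_k/\rho_k)^\kappa$. Since $h_k\leq A_k$ we have $r_k/\rho_k\to0$, and $h_k/r_k\to0$ by \eqref{e:initial}. For each $R>0$ and large $k$ we have $N_k(Rr_k)\leq2R^\kappa h_k$ and $m_k(Rr_k)=o(h_k)$. Theorem \ref{t:blowup} gives an entire minimizer $f\neq0$ with $|f|\leq C|x|^\kappa$. By Theorem \ref{t:linear}(c), this bound forces the frequency to be at least $\kappa$ at the origin and at most $\kappa$ at infinity. So $f$ is $\kappa$-homogeneous, against Theorem \ref{t:linear}(d).
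\end{proof}

\begin{corollary}\label{c:reverse}
Let $L(r)=r^{-2}\int_{\bC_r}|y|^2d\|T\|$. For every $\delta>0$ there is $C_\delta$ such that, under Assumption \ref{a:main},
\[
N(r/4)\leq\delta N(r)+C_\delta\bigl(L(r)^{1/2}+m(r)\bigr)\qquad\text{for }r\leq\min\{\rho,1/C_\delta\}.
\]
\end{corollary}

\begin{proof}
Suppose that the inequality fails, with $C_\delta=k$, at radii $4r_k\leq1/k$. Apply Theorem \ref{t:blowup} with $h_k=N_k(4r_k)$. By (i) the limit vanishes. Hence $N_k(r_k)=o(h_k)$, a contradiction.
\end{proof}

\section{Tangent functions and splitting}\label{s:tangent}

\begin{theorem}[Unique tangent function]\label{t:tangent}
For all $\lambda>1$ and $\eta>0$ there are $\tau>0$ and $C$ with the following property. Suppose that Assumption \ref{a:main} holds and that, writing $t=r/\rho$,
\begin{equation}\label{e:hyp}
N(r)\leq At^{\lambda-\tau/4},\qquad m(r)\leq At^{\lambda+\eta}\qquad\text{for }r\leq\rho .
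\end{equation}
Then $N(r)\leq CAt^\lambda$. All the limits given by Theorem \ref{t:blowup} for $T_k=T$ and $h_k=r_k^\lambda$ are equal to one $\lambda$-homogeneous map $f$, and $|f(x)|\leq CA(|x|/\rho)^\lambda$. If $f=0$, then $N(r)=O(r^{\lambda+\tau/8})$.
\end{theorem}

We call $f$ the \emph{tangent function of degree $\lambda$}.

\begin{corollary}[Splitting]\label{c:split}
If the tangent function is nonzero and separated, then $T$ is decomposable at the origin.
\end{corollary}

\begin{proof}
Let $c$ be as in Theorem \ref{t:linear}(d). By Theorem \ref{t:blowup}(iii) and the uniqueness of $f$, in a neighborhood of the origin $\spt T$ meets the set $\{|y|=\frac c2|x|^\lambda\}$ only at the origin. In this neighborhood the boundary of $T_1=T\res\{|y|>\frac c2|x|^\lambda\}$ is a flat $1$-chain supported in a point, so it vanishes. Finally $0\in\spt T_1$, because $f\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:tangent}}
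Choose $0<\tau\leq\frac14\min\{\frac\alpha4,\eta\}$ so small that neither $(\lambda-\tau,\lambda)$ nor $(\lambda,\lambda+\tau)$ contains a multiple of $\sigma$. We use slices centered at the origin and define, for almost every $r$,
\[
H(r)=\gamma_r(|y|^2d\theta),\qquad W(r)=D(r)-\lambda H(r).
\]

\textit{Step 1. An inequality on each slice.} Let $\lambda'=\lambda\pm\tau$. We claim that for almost every $r$
\begin{equation}\label{e:slice}
(\lambda+\lambda')D\leq2r\ell+\lambda\lambda'H+\mathrm{Err},\qquad\mathrm{Err}=C\bigl(r^{1+\alpha/4}\ell+rN^2+Nm\bigr).
\end{equation}
If $\ell\leq r^{1+\alpha}$, Proposition \ref{p:comp} applies with $\eps\leq r^{\alpha/4}$. By the choice of $\tau$ we have $(\mu-\lambda)(\mu-\lambda')\geq0$ for every frequency $\mu$, hence
\[
(\lambda+\lambda')\sum\mu A_\mu\leq\sum\mu^2A_\mu+\lambda\lambda'\sum A_\mu .
\]
Now \eqref{e:slice} follows from \eqref{e:comp1}--\eqref{e:fourier}, using $\psi=|y|^2$ in \eqref{e:comp2} and $\sum\mu A_\mu\leq Cr\ell$. If $\ell>r^{1+\alpha}$, then \eqref{e:initial} gives $D\leq Cr^{1+\alpha}\ell$ and $H\geq-N^2\ell/r\geq-Cr^{1+2\alpha}\ell$, so \eqref{e:slice} is trivial.

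\textit{Step 2. Monotonicity.} Write
\[
\vec T=a\,e_r\wedge e_\theta+e_r\wedge b+c\wedge e_\theta+d,\qquad b,c\in\R^n,\quad d\in\Lambda_2\R^n,
\]
and let $\varsigma=(a^2+|b|^2)^{1/2}$, the norm of the tangential gradient of $|x|$. Let $[\phi]$ denote the measure on $(0,\rho)$ obtained by pushing $\phi\|T\|$ forward under $r=|x|$. By the coarea formula and Stokes' theorem, $H$ agrees almost everywhere with a function of locally bounded variation, and
\[
dD=[2(1-a)],\qquad\ell\,dr=[\varsigma-a],\qquad H\,dr=[a|y|^2/r],\qquad dH=[2y\cdot c/r].
\]
The boundary does not contribute, because $d\theta$ vanishes on it. Now $2(1-\varsigma)\geq1-\varsigma^2\geq|c|^2$. Completing the square, and setting $dS=[\,|c-\lambda y/r|^2]$, we get
\[
dW\geq2\ell\,dr+dS-\lambda^2[|y|^2/r^2]\geq(2r\ell-\lambda^2H)\frac{dr}r+dS-Cr^{2\alpha}dD .
\]
By \eqref{e:slice}, $2r\ell-\lambda^2H\geq(\lambda+\lambda')W-\mathrm{Err}$. Therefore, for both signs,
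\begin{equation}\label{e:weiss}
d\bigl(t^{-(2\lambda\pm\tau)}W\bigr)\geq t^{-(2\lambda\pm\tau)}(dS-d\nu),\qquad d\nu=\mathrm{Err}\,\frac{dr}r+Cr^{2\alpha}dD .
\end{equation}
From \eqref{e:coarea} and \eqref{e:hyp} we have $\nu((0,r))\leq CA^2t^{2\lambda+2\tau}$. By \eqref{e:coarea} and \eqref{e:initial}, every dyadic interval contains a set of positive measure of radii with $\ell\leq r$, and at such radii $|W|\leq CN^2\leq CA^2t^{2\lambda-\tau/2}$.

We integrate \eqref{e:weiss} with the lower sign, starting from such radii and letting them tend to zero. This gives $W\geq-CA^2t^{2\lambda+2\tau}$. We then integrate \eqref{e:weiss} with the upper sign, up to such a radius in $(\rho/2,\rho)$, and obtain
\begin{equation}\label{e:S}
S((0,r))\leq CA^2t^{2\lambda+\tau}\qquad\text{for }r\leq\rho/2 .
\end{equation}

\textit{Step 3. Convergence of the slices.} For a smooth $\psi(\theta,y)$ let $\Psi(r)=\gamma_r\bigl(\psi(\theta,y/(At^\lambda))\,d\theta\bigr)$. By Stokes' theorem,
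\[
d\Psi=\Bigl[\frac1{Art^\lambda}\,\partial_y\psi\cdot\Bigl(c-\lambda a\frac yr\Bigr)\Bigr].
\]
We bound $|c-\lambda ay/r|$ by $|c-\lambda y/r|+\lambda(1-a)|y|/r$ and use $\|T\|(\bC_r)\leq Cr^2$. By \eqref{e:S}, \eqref{e:initial} and \eqref{e:hyp}, the variation of $\Psi$ on $[r/2,r)$ is at most
\begin{equation}\label{e:var}
\frac C{At^\lambda}\Bigl(S((0,r))^{1/2}+r^{2\alpha}N(r)\Bigr)\sup|\partial_y\psi|\leq Ct^{\tau/2}\sup|\partial_y\psi|,
\end{equation}
where the supremum is taken over $|y|\leq Ct^{-\tau/4}$. For $\psi=|y|^2$ we find $H=A^2t^{2\lambda}(H_0+O(t^{\tau/4}))$ with $|H_0|\leq C$. Since $L(r)\leq r^{-2}\int_0^rH(s)s\,ds+Cr^{2\alpha}N(r)^2$, it follows that
\[
L(r)\leq CA^2t^{2\lambda}\bigl(|H_0|+t^{\tau/4}\bigr).
\]
Iterating Corollary \ref{c:reverse} with $\delta=4^{-\lambda-1}$ we conclude that $N(r)\leq CAt^\lambda$, and that $N(r)=O(r^{\lambda+\tau/8})$ if $H_0=0$.

Theorem \ref{t:blowup} now applies with $h_k=r_k^\lambda$ to every sequence $r_k\to0$. By \eqref{e:var}, $\Psi$ has a limit at $0$ for each compactly supported $\psi$. So, by Theorem \ref{t:blowup}(i), for any limit $f$ the integrals $\int\sum_i\psi(\theta,s^{-\lambda}f_i(s,\theta))\,d\theta$ depend neither on $s$ nor on the sequence. Hence $f$ is unique and $\lambda$-homogeneous. The choice $\psi=|y|^2$ shows that $H_0=0$ if $f=0$. \qed

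\section{Expansion at indecomposable points}\label{s:expansion}

At an indecomposable point the current has a single-valued Taylor expansion of every order. We need this fact with uniform constants, both at unit scale and at small scales. For $s\notin\NN$ we write $C^s$ for the H\"older space of order $s$.

\begin{prop}\label{p:expansion}
Suppose that Assumption \ref{a:main} holds and that $T$ is indecomposable at the origin. Let $\kappa>3$ be irrational and $N(\rho)\leq A\leq K\rho^3$. Assume one of the following:
\begin{enumerate}[(a)]
\item $A=1$ and $\|g\|_{C^{\kappa-1}(U_\rho)}\leq K$;
\item $\|g(\rho\,\cdot)\|_{C^{\kappa+1}(U_1)}\leq K$ and $\|\rho^2\cE[0](\rho\,\cdot)\|_{C^{\kappa-2}(B_1)}\leq A$.
\end{enumerate}
Then there is a polynomial $P$ of degree less than $\kappa$ with
\begin{equation}\label{e:P}
P|_\R=0,\qquad DP(0)=0,\qquad\sup\nolimits_{B_\rho}|P|\leq CA,
\end{equation}
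such that, after shearing by $P$,
\[
N(r)+m(r)\leq CA(r/\rho)^\kappa\qquad\text{for }r\leq\rho/C .
\]
The constant $C$ depends only on $n,Q,\alpha,\Lambda,K$ and $\kappa$.
\end{prop}

\begin{proof}
A polynomial $P$ of degree less than $\kappa$ which satisfies \eqref{e:P} is bounded in $C^3(B_\rho)$, because $A\leq K\rho^3$. So we may shear by it. Let $N_P$ and $m_P$ be the resulting quantities, and set
\[
\ord(P)=\sup\{s:N_P(r)=O(r^s)\}.
\]
By \eqref{e:shear}, $N_P(\rho/C)\leq CA$. Moreover
\begin{equation}\label{e:EP}
\|\rho^2\cE[P](\rho\,\cdot)\|_{C^{\kappa-2}(B_{1/C})}\leq CA .
\end{equation}
In case (a) this only says that $\cE[P]$ is bounded in $C^{\kappa-2}$. In case (b) it holds because the Euler--Lagrange expression of the metric $g(\rho\,\cdot)$ depends in a Lipschitz way on the polynomial $\rho^{-1}P(\rho\,\cdot)$. By \eqref{e:EP} and Taylor's theorem, for every integer $l\geq1$,
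\begin{equation}\label{e:mP}
\cE[P]=O(|x|^{l-1})\quad\Longrightarrow\quad m_P(r)\leq CA(r/\rho)^{\min\{l+1,\kappa\}} .
\end{equation}

For each integer $1\leq l<\kappa$ we construct a polynomial $P_l$, of degree at most $l$, which satisfies \eqref{e:P} and
\begin{equation}\label{e:ind}
\cE[P_l]=O(|x|^{l-1}),\qquad\ord(P_l)>l .
\end{equation}
By \eqref{e:initial} we can take $P_1=0$. Suppose that $P_l$ is given.

We first claim that $\ord(P_l)\geq l+1$. Otherwise $\lambda=\ord(P_l)$ lies in $(l,l+1)$. Since $m_{P_l}(r)=O(r^{l+1})$, Theorem \ref{t:tangent} applies with some constant in place of $A$. The tangent function of degree $\lambda$ is nonzero by the definition of $\ord$, and separated because $\lambda\notin\NN$. By Corollary \ref{c:split}, $T$ would be decomposable.

If $l+1>\kappa$, the claim, \eqref{e:mP} and Corollary \ref{c:scaling} prove the proposition with $P=P_l$. Assume then that $l+1<\kappa$. If $R$ is a homogeneous polynomial of degree $l+1$, then
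\begin{equation}\label{e:linearized}
\cE[P_l+R]=\cE[P_l]-\Delta R+O(|x|^l).
\end{equation}
Let $R$ be the one with $R=\partial_2R=0$ on $\R$ whose Laplacian is the term of degree $l-1$ of $\cE[P_l]$. By \eqref{e:EP}, $P'=P_l+R$ satisfies \eqref{e:P}. We have $\cE[P']=O(|x|^l)$, and $\ord(P')\geq l+1$ by \eqref{e:shear}.

Take $\tau$ from Theorem \ref{t:tangent} for $\lambda=l+1$ and $\eta=\min\{1,\kappa-l-1\}$. The second inequality of \eqref{e:hyp} holds for $P'$, with constant $CA$, by \eqref{e:mP}. The first follows from Corollary \ref{c:scaling}, used with an irrational exponent in $(l+1-\frac\tau4,l+1)$. Hence there is a tangent function $f$ of degree $l+1$, with $|f|\leq CA(|x|/\rho)^{l+1}$. Let $P^*$ be the harmonic polynomial of Theorem \ref{t:linear}(d), with $P^*=0$ if $f=0$. It is one of the values of $f$ on the upper half plane, so $P_{l+1}=P'+P^*$ satisfies \eqref{e:P}. By \eqref{e:linearized}, $\cE[P_{l+1}]=O(|x|^l)$.

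After shearing by $P_{l+1}$, Theorem \ref{t:tangent} applies again, and the tangent function is the separated map $f\ominus P^*$. It vanishes by Corollary \ref{c:split}. Therefore $\ord(P_{l+1})>l+1$, which is \eqref{e:ind} for $l+1$.
\end{proof}

\section{Proof of Theorem \ref{t:nowhere}: Corrugated boundaries}\label{s:corrugation}

Fix $\Gamma\in\mathscr C(M)$ and an irrational number $\kappa>3$. Choose coordinates $z\in\R^{2+n}$ near $\Gamma(I)$ in which $\Gamma(t)=(t,0)$. Let $w(t)=(0,\cos t,\sin t,0,\ldots,0)$ and
\[
\Gamma_k(t)=(t,0)+k^{-\kappa}\chi(t)\,w(kt),
\]
where $\chi$ is a cutoff function equal to $1$ near $I$, and $\Gamma_k=\Gamma$ outside its support. Then $\Gamma_k\to\Gamma$ in $C^l$ for every $l<\kappa$. As $\Gamma$ and $\kappa$ are arbitrary, it suffices to show that $\Gamma_k$ is not in the closure of $\mathcal W(I,j)$ when $k$ is large.

Suppose that it is, for infinitely many $k$. There are then diffeomorphisms of $M$, converging smoothly to the identity, which take $\Gamma_k$ to an element of $\mathcal W(I,j)$. Pulling back by them we obtain metrics $g_k$ converging smoothly to $g$, and $g_k$-minimizing currents $T_k$ which are $j$-flat and indecomposable at points $\Gamma_k(t_k)$, $t_k\in I$. We pass to subsequences freely. In particular the multiplicity $Q\geq2$ is independent of $k$.

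\textit{Step 1. The estimate at unit scale.} Near $\Gamma(I)$, the map $\Xi_k(z)=z+k^{-\kappa}w(kz_1)$ takes the first axis to $\Gamma_k$. These maps are bounded in $C^\kappa$ and converge to the identity in $C^3$. Choose affine maps $\mathsf L_k(z)=(t_k,0)+\mathsf M_kz$, preserving the oriented first axis, such that in the coordinates given by $\Xi_k\circ\mathsf L_k$ the metric is Euclidean at the origin and the half planes $\pi^\pm$ are $\{y=0,\pm x_2\geq0\}$. We may assume that $\mathsf M_k$ converges to an invertible matrix $\mathsf M$, and that $kt_k$ converges modulo $2\pi$ to some $t_0$.

The transition maps from normal coordinates to the new ones are bounded in $C^3$, and their differential at the origin may be taken to be the identity. By \eqref{e:jflat} and the constancy theorem, Assumption \ref{a:main} holds with $\alpha=1/j$ and with $\Lambda$ and $\rho$ independent of $k$. The metrics are bounded in $C^{\kappa-1}$. Proposition \ref{p:expansion}(a) gives a bounded sequence of polynomials $P_k$ such that, after shearing by $P_k$,
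\begin{equation}\label{e:growth}
N_k(r)+m_k(r)\leq Cr^\kappa\qquad\text{for }r\leq1/C,
\end{equation}
with $C$ independent of $k$. Let $\cE_k$ be the expression $\cE[0]$ in the sheared coordinates.

\textit{Step 2. The mean curvature at scale $1/k$.} Set $\mathsf S_k(x,y)=(x,y+P_k(x))$. The sheared coordinates are given by $\mathsf L_k\circ\Psi_k$, where
\[
\Psi_k=\mathsf S_k+k^{-\kappa}Y_k(k\mathsf S_k),\qquad Y_k(z)=\mathsf M_k^{-1}w\bigl(kt_k+(\mathsf M_kz)_1\bigr).
\]
The maps $Y_k$ converge smoothly on compact sets to $Y(z)=\mathsf M^{-1}w(t_0+(\mathsf Mz)_1)$. Let $V(x)\in\R^n$ be the $y$-component of $Y(x,0)$. The vectors $e_1$, $\mathsf M^{-1}e_2$ and $\mathsf M^{-1}e_3$ are linearly independent, so they do not all lie in $\{y=0\}$. Hence
\begin{equation}\label{e:V}
V\text{ is bounded on }\R^2\text{ and is not constant on }\R .
\end{equation}

The metrics $\mathsf L_k^*g_k$ are bounded in every $C^l$, and their values at the origin converge to the Euclidean metric. Thus $\cE_k(x)$ is a function of $\Psi_k$, $D\Psi_k$ and $D_x^2\Psi_k$ at $(x,0)$ which is smooth uniformly in $k$ and affine in the last argument. For $|x|\leq R/k$, the coefficients of its principal part converge to those of $-\Delta$ acting on the $y$-component. Let $\bar\cE_k$ be the same function evaluated on $\mathsf S_k$ in place of $\Psi_k$. It is bounded in every $C^l$. Since $\Psi_k-\mathsf S_k$ and its first derivatives are $O(k^{1-\kappa})$, we get
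\[
k^{\kappa-2}(\cE_k-\bar\cE_k)(x/k)\to-\Delta V(x)\qquad\text{smoothly on compact sets.}
\]
Let $\Pi$ map a function to the sum of the terms of degree less than $\kappa-2$ in its Taylor series at the origin. By \eqref{e:growth}, $\Pi\cE_k=0$. By Taylor's theorem, and because $\kappa\notin\NN$, $k^{\kappa-2}(\bar\cE_k-\Pi\bar\cE_k)(x/k)\to0$. Consequently
\begin{equation}\label{e:forcing}
k^{\kappa-2}\cE_k(x/k)\to\Pi\Delta V-\Delta V\qquad\text{smoothly on compact sets.}
\end{equation}

\textit{Step 3. The blow-up.} The right hand side of \eqref{e:forcing} extends to an entire function on $\mathbb C^2$. By d'Alembert's formula there is a real analytic $v:\R^2\to\R^n$ with
\begin{equation}\label{e:v}
\Delta v=\Pi\Delta V-\Delta V,\qquad v=\partial_2v=0\ \text{ on }\R .
\end{equation}
We shear once more, by $k^{-\kappa}v(kx)$. For each fixed $R$ this function tends to zero in $C^3(B_{R/k})$. So, for large $k$, Assumption \ref{a:main} holds in the new coordinates with $\rho=R/k$ and a fixed $\Lambda$. By \eqref{e:shear}, \eqref{e:growth}, \eqref{e:forcing} and \eqref{e:v}, in these coordinates
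\begin{equation}\label{e:chart2}
N_k(R/k)\leq C_Rk^{-\kappa},\qquad k^{\kappa-2}\cE[0](x/k)\to0\ \text{ smoothly on compact sets.}
\end{equation}
We apply Theorem \ref{t:blowup} with $h_k=k^{-\kappa}$ and obtain a locally Dir-minimizing $(Q-\frac12)$-map $f$ on $\R^2$, the limit of $T_k$ under the maps $(x,y)\mapsto(kx,k^\kappa y)$. By Theorem \ref{t:blowup}(iii) and \eqref{e:growth}, all its values satisfy
\begin{equation}\label{e:fgrowth}
|f_i(x)+v(x)|\leq C|x|^\kappa\qquad\text{on }\R^2 .
\end{equation}

\textit{Step 4. Conclusion.} In the last coordinates the coefficients of the metric, composed with the dilation by $1/k$, are bounded in every $C^l(U_1)$. By \eqref{e:chart2} we can apply Proposition \ref{p:expansion}(b) for large $k$, with $\rho=1/k$, $A=Ck^{-\kappa}$ and \emph{any} irrational exponent $\kappa'>3$. We get polynomials $\tilde P_k$ such that the polynomials $k^\kappa\tilde P_k(\cdot/k)$ form a bounded sequence and
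\[
|y-\tilde P_k(x)|\leq C_{\kappa'}k^{-\kappa}|kx|^{\kappa'}\qquad\text{on }\spt T_k\cap\{|kx|<1/C_{\kappa'}\}.
\]
In the limit we find a polynomial $P$ with $|f\ominus P|=O(|x|^{\kappa'})$. By Corollary \ref{c:uc}, all the values of $f$ are equal to one harmonic function $h$ which vanishes on $\R$.

Since $Q\geq2$, the map $f$ has at least one value on each side of $\R$. So \eqref{e:fgrowth} and \eqref{e:V} show that $h+v+V$ has polynomial growth on the whole plane. By \eqref{e:v} its Laplacian is a polynomial, and by Liouville's theorem it is a polynomial itself. But on $\R$ it equals $V$, which contradicts \eqref{e:V}. This proves Theorem \ref{t:nowhere}, and with it Theorem \ref{t:bdry}. \qed

\section{Proof of Theorem \ref{t:main}: Removing the isolated singularities}\label{s:final}

Let $g$ be a metric on $\R^{2+n}$ as in Theorem \ref{t:main}. By the maximum principle there are no closed branched minimal surfaces, and the minimizers for all curves near a given one lie in a fixed compact set. Hence minimizers exist and, when $\Gamma_k\to\Gamma$, minimizers for $\Gamma_k$ subconverge as currents and as varifolds to a minimizer for $\Gamma$.

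Let $\mathcal O_1$ be the set of curves all of whose minimizers have density $\frac12$ at every boundary point. By \eqref{e:cone} the boundary densities belong to $\{\frac12,\frac32,\ldots\}$, and by the boundary monotonicity formula \cite{AllB,DDHM} they are upper semicontinuous under the convergence above. Hence $\mathcal O_1$ is open.

Call a minimizer \emph{classical} if it has the form $F_\#\cur\Sigma$, where $\Sigma$ is a compact Riemann surface with no closed components, and $F$ is a smooth conformal harmonic map which is injective outside a finite set, is an immersion along $\partial\Sigma$, and maps $\partial\Sigma$ diffeomorphically onto $\Gamma$. By Theorems \ref{t:bdry} and \ref{t:known}, every minimizer for a curve in $\mathcal R\cup\mathcal O_1$ is classical. Indeed, the local disks patch together to a compact surface. Each of its components must reach the boundary, and there its multiplicity is one.

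\subsection{Removing a collar}
Restricting a minimizer is a standard way to force uniqueness, cf.\ \cite{Morgan78,CMMS}.

\begin{lemma}\label{l:collar}
Let $\Gamma\in\mathcal R\cup\mathcal O_1$ and let $T=F_\#\cur\Sigma$ be a minimizer. There are subsurfaces $\Sigma'\subset\Sigma$ such that $\Gamma'=F(\partial\Sigma')$ belongs to $\mathcal O_1$, is as close to $\Gamma$ as we wish, and has $F_\#\cur{\Sigma'}$ as its only minimizer. If $F$ is an embedding, then no nonzero Jacobi field on $\Sigma'$ vanishes on $\partial\Sigma'$.
\end{lemma}

\begin{proof}
Remove from $\Sigma$ a thin collar of $\partial\Sigma$ whose inner boundary avoids the finite set where $F$ is branched or not injective. Let $\Sigma'$ be the rest, and let $K$ be the current carried by the collar. Then $T-K$ is a minimizer for $\Gamma'$ and has density $\frac12$ along $\Gamma'$.

If $T'$ is any minimizer for $\Gamma'$, then $T'+K$ is a minimizer for $\Gamma$, and there is no cancellation in this sum. So $T'+K$ is classical and contains the collar. At all but finitely many points of $\Gamma$ both $T$ and $T'+K$ have density $\frac12$, and near such points both coincide with $K$. All their components reach $\Gamma$. By unique continuation for smooth minimal surfaces, $T'+K=T$.

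Finally, extend by zero a Jacobi field on $\Sigma'$ which vanishes on $\partial\Sigma'$. The extension minimizes the nonnegative second variation of $\Sigma$. Hence it is a Jacobi field on $\Sigma$, and it is zero by unique continuation.
\end{proof}

\subsection{Transversality}

\begin{prop}\label{p:transv}
The curves all of whose minimizers are smooth and embedded are dense in $\mathcal O_1$.
\end{prop}

\begin{proof}
For $n=1$ there are no interior singularities, so let $n\geq2$. Fix $\Gamma_0\in\mathcal O_1$. Let $\mathcal X$ be the separable Hilbert space of maps $X:\mathsf S\to\R^{2+n}$ whose Fourier coefficients on each circle satisfy $\sum e^{|l|}|\hat X_l|^2<\infty$. It is continuously and densely embedded in $C^\infty$. We work in a ball of $\mathcal X$ on which $\Gamma_0+X\in\mathcal O_1$, and show that the set of those $X$ which have a singular minimizer is meager.

\textit{Step 1. Marking the singularities.} Let $F_\#\cur\Sigma$ be a singular minimizer for $\Gamma_0+X_0$. We identify $\partial\Sigma$ with $\mathsf S$ so that $F=\Gamma_0+X_0$ there. We mark interior points $p_1,\ldots,p_J$ of $\Sigma$: all the branch points if there are any, and otherwise two points with the same image. Let $q_i$ be the multiplicity of $F$ at $p_i$, and $\pi_i$ its oriented tangent plane there. We claim that $\vartheta_0=(F(p_i),\pi_i)_i$ belongs to a manifold $\mathcal P$, taken from a fixed countable list, with
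\begin{equation}\label{e:dim}
\dim\mathcal P<n\sum_i(2q_i+1).
\end{equation}
In the first case $q_i\geq2$, and the manifold of all $J$-tuples of points and planes has dimension $J(3n+2)<5nJ$. In the second case the right hand side of \eqref{e:dim} is $6n$, while a point with two planes depends on $5n+2$ parameters. This suffices if $n\geq3$. If $n=2$, we use that $\cur{\pi_1}+\cur{\pi_2}$ is minimizing, being part of a tangent cone. By Morgan's theorem \cite{Morgan82}, the two planes are complex lines for one orthogonal complex structure. That is, they have the same self-dual part or the same anti-self-dual part. Each of these conditions has codimension $2$, so $\dim\mathcal P=10<12$.

\textit{Step 2. A nonlinear operator.} Near $p_i$, in a conformal coordinate, $F(z)=F(p_i)+\operatorname{Re}(a_iz^{q_i})+O(|z|^{q_i+1})$ with $a_i\neq0$ isotropic. Use affine coordinates $(x,y)\in\pi_i\times\pi_i^\perp$ which are orthonormal at $F(p_i)$. A punctured neighborhood of $p_i$ is then the graph of a function $u_i$ on the $q_i$-fold cover of a punctured disk, with
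\begin{equation}\label{e:ui}
|D^lu_i|\leq C_l|x|^{1+1/q_i-l}.
\end{equation}
Give $\dot\Sigma=\Sigma\setminus\{p_i\}_i$ the induced metric, and let $\varrho>0$ be a smooth function equal to $|x|$ near the punctures. Let $\mathcal V$ be a smooth bundle of $n$-planes transversal to $F$, equal to $\pi_i^\perp$ near $p_i$. For $\beta\in\R$, let $W^{k}_\beta$ be the space of sections of $\mathcal V$ with
\[
\sum_{l\leq k}\int_{\dot\Sigma}\bigl|\varrho^{l-\beta}\nabla^lv\bigr|^4\varrho^{-2}<\infty,
\]
where for $k=2$ we also require $v=0$ on $\partial\Sigma$. Fix $\beta$ with $1<\beta<1+1/\max q_i$.

Let $\mathsf E$ be a linear operator which extends maps on $\partial\Sigma$ smoothly, with support in a collar away from the $p_i$. For $\vartheta\in\mathcal P$ near $\vartheta_0$, let $\mathsf A_{i,\vartheta}$ be affine maps, depending smoothly on $\vartheta$ and equal to the identity at $\vartheta_0$, which take the $i$-th entry of $\vartheta_0$ to that of $\vartheta$. With cutoff functions $\chi_i$ equal to $1$ near $p_i$, set
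\begin{equation}\label{e:G}
G(X,\vartheta,v)=F+v+\mathsf E(X-X_0)+\sum_i\chi_i\,(\mathsf A_{i,\vartheta}-\mathrm{id})(F+v).
\end{equation}
Let $\mathcal M(X,\vartheta,v)$ be the Euler--Lagrange expression of the area of $G$ with respect to $v$. Near $p_i$ it equals, up to a fixed factor, $\cE[u_i+v]$ computed for the metric $\mathsf A_{i,\vartheta}^*g$. This operator is quasilinear, and elements of $W^2_\beta$ satisfy $|v|+\varrho|\nabla v|\leq C\varrho^\beta$. Hence $\mathcal M$ is a $C^1$ map from a neighborhood of $(X_0,\vartheta_0,0)$ in $\mathcal X\times\mathcal P\times W^2_\beta$ to $W^0_{\beta-2}$.

\textit{Step 3. The linearization.} If we identify $\mathcal V$ with the normal bundle, then $\partial_v\mathcal M$ at $(X_0,\vartheta_0,0)$ is the Jacobi operator $\mathcal J$. By \eqref{e:ui}, at $p_i$ it is asymptotic at a power rate to $n$ copies of the Laplacian on the flat cone of angle $2\pi q_i$. Its indicial roots there are the multiples of $1/q_i$, each with multiplicity $2n$ (the root $0$ corresponds to $1$ and $\log\varrho$).

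We use three facts from the theory of Lockhart and McOwen \cite{LM}. If $\beta$ is not an indicial root, then $\mathcal J:W^2_\beta\to W^0_{\beta-2}$ is Fredholm, with an index that we denote by $\ind(\beta)$. The annihilator of its range is the kernel of $\mathcal J$ in $W^2_{-\beta}$, so that $\ind(\beta)=-\ind(-\beta)$. Finally, $\ind(-\beta)-\ind(\beta)$ is the total multiplicity of the roots in $(-\beta,\beta)$. There are $2q_i+1$ such roots at $p_i$, and so
\begin{equation}\label{e:index}
\ind(\beta)=-n\sum_i(2q_i+1).
\end{equation}

The full differential of $\mathcal M$ is surjective. Otherwise some nonzero Jacobi field $\phi\in W^2_{-\beta}$ would be orthogonal to $\partial_X\mathcal M(Z)=\mathcal J((\mathsf EZ)^\perp)$ for every $Z\in\mathcal X$. By Green's formula, the conormal derivative of $\phi$ on $\partial\Sigma$ would be orthogonal to every $Z$, hence zero. As $\phi$ vanishes on $\partial\Sigma$ and every component of $\Sigma$ has boundary, unique continuation gives $\phi=0$.

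So near $(X_0,\vartheta_0,0)$ the zero set of $\mathcal M$ is a separable $C^1$ Banach manifold. Its projection to $\mathcal X$ is Fredholm, of index $\dim\mathcal P+\ind(\beta)$, which is negative by \eqref{e:dim} and \eqref{e:index}. By Smale's theorem \cite{Smale} the image of this projection is meager.

\textit{Step 4. Countably many neighborhoods suffice.} There are countably many choices for the smooth surface $\Sigma$, the multiplicities $q_i$ and the manifold $\mathcal P$. Fix one of them. Consider all the tuples $(X,\mathsf h,F,p_1,\ldots,p_J)$ of this type which arise in Step 1, where $\mathsf h$ is a smooth metric on $\Sigma$ for which $F$ is conformal and harmonic. With the norm topology for $X$ and the $C^\infty$ topology for $\mathsf h$ and $F$, they form a second countable space.

Let a sequence of tuples converge to the one considered above. The coefficients $a_i$ converge, so the corresponding parameters $\vartheta$ converge to $\vartheta_0$. After applying $\mathsf A_{i,\vartheta}^{-1}$, the surfaces are graphs near $p_i$ of functions which satisfy \eqref{e:ui} with uniform constants, and which converge smoothly to $u_i$ away from the puncture. Since $\beta<1+1/q_i$, they converge in the weighted norm. Away from the punctures we use the implicit function theorem. It follows that the surfaces are eventually reparametrizations of maps \eqref{e:G} with $v\to0$ in $W^2_\beta$, and of course $\mathcal M(X,\vartheta,v)=0$. By Step 3, every tuple has a neighborhood whose projection to $\mathcal X$ is meager. Countably many such neighborhoods cover all the tuples.
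\end{proof}

\subsection{Conclusion}
Let $\mathcal O$ be the set of curves which bound exactly one minimizer, this minimizer being smooth and embedded, with no nonzero Jacobi field vanishing on the boundary.

By Theorem \ref{t:bdry} the set $\mathcal R$ is dense. By Lemma \ref{l:collar} so is $\mathcal O_1$. By Proposition \ref{p:transv} the curves of $\mathcal O_1$ with smooth embedded minimizers are dense, and a second application of Lemma \ref{l:collar} shows that $\mathcal O$ is dense.

To see that $\mathcal O$ is open, let $\Gamma_k\to\Gamma\in\mathcal O$ and let $\Sigma$ be the minimizer for $\Gamma$. Any minimizers $T_k$ for $\Gamma_k$ converge to $\cur\Sigma$ as varifolds. By Allard's interior and boundary regularity theorems \cite{All,AllB} and Schauder estimates, for large $k$ they are smooth embedded surfaces, and they converge smoothly to $\Sigma$. The Jacobi operator of $\Sigma$ with Dirichlet conditions is invertible, so the same is true for $T_k$. By the implicit function theorem, $\Gamma_k$ bounds only one minimal surface in a fixed $C^{2,1/2}$ neighborhood of $\Sigma$. Hence $\Gamma_k\in\mathcal O$ for large $k$, and Theorem \ref{t:main} is proved. \qed

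\end{document}
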